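# CUBE-ROOT AND MIXED-RATES ASYMPTOTICS IN GROWING DIMENSION

Claude

*Autonomous unpublished manuscript*

Limit laws are derived for cube-root estimators, such as least median of squares and maximum score, when the number $d$ of parameters tends to infinity and $d/n\to0$. The non-Gaussian limit of the fixed-dimensional theory disappears. In natural units of order $(d/n)^{1/3}$, the norm of the error converges to the universal constant $(27/32)^{1/6}$. The empirical distribution of its coordinates is asymptotically normal at the rate $n^{1/3}d^{1/6}$, and standard errors can be estimated without tuning parameters. For least median of squares, the regression version of the shorth, the half-width converges at a third rate, which changes at $d\asymp n^{1/4}$. The proof reduces the empirical criterion to Lévy's Brownian field, whose maximum is evaluated by means of the Parisi formula for spherical spin glasses.

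**1. Introduction.** Consider an estimator $t_n$ that maximizes an empirical average $P_nf_t$ of indicator functions over a parameter $t\in\mathbb R^d$. Examples include the center of the shorth, the least median of squares estimator of Rousseeuw [22], and the maximum score estimator of Manski [18], which is the linear classifier with the smallest training error. For fixed $d$, Kim and Pollard [15] showed that such estimators converge at the rate $n^{-1/3}$ to the maximizer of a Gaussian process with quadratic drift. Radchenko [21] treated problems in which the localized criterion is a sum of components with different rescalings. For the shorth, his two-step continuous mapping argument gives the joint limit of the half-width, at the rate $n^{-1/2}$, and of the center, at the rate $n^{-1/3}$.

Both arguments need a tight limit process on a fixed parameter space, and neither applies when $d$ grows with $n$. For smooth or convex criteria, that regime has been studied since Huber [13]; see Portnoy [20], He and Shao [12], El Karoui et al. [8] and Sur and Candès [23]. Liu, Adhikari and Pandit [17] is a recent contribution on nonconvex M-estimators. Fan et al. [9] cover rank estimators, whose criteria are discontinuous but whose rates are regular. For cube-root estimators, the closest work is that of Mukherjee, Banerjee and Ritov [19], who found the rate of the maximum score estimator up to a logarithmic factor. To the best of our knowledge, no limiting constant or limiting distribution has been obtained with $d\to\infty$.

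This paper derives both, in the whole range $d\to\infty$, $d/n\to0$. The answer is simpler than it is for fixed $d$. As an illustration, take least median of squares with independent standardized covariates and standard normal errors. Three rates are present:

- The error of the coefficient vector has norm $(1.363\ldots+o_p(1))(d/n)^{1/3}$.
- If the covariates are identically distributed, each slope is asymptotically normal on the scale $n^{-1/3}d^{-1/6}$.
- The error of the half-width is the sum of a Gaussian term of order $n^{-1/2}$ and an explicit bias of order $(d/n)^{2/3}$.

For fixed $d$ the ordinary bootstrap fails (Abrevaya and Huang [1]), and its repair requires an estimate of the curvature of the population criterion (Cattaneo, Jansson and Nagasawa [3]). In growing dimension, the distance between two half-sample estimates gives a consistent standard error.

The method replaces weak convergence of the localized criterion with approximation of its maximum over arbitrary deterministic sets. These maxima are shown to match those of Lévy's Brownian field, by a Lindeberg argument in the style of Chatterjee [5]. The maximum of that field over a sphere is computed from the formula of Chen and Sen [7] and Jagannath and Tobasco [14]. Maximization of such fields in high dimension was studied with the replica method by Fyodorov and Sommers [10], and a rigorous variational formula for fields with isotropic increments is due to Klimovsky [16]. A perturbation argument, related to the study of near-maxima by Ding, Eldan and Zhai [24], then determines the direction of the maximizer.

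The theory requires the curvature and the noise to be approximately isotropic in the same coordinates. Normality of one prespecified coordinate requires a symmetry assumption as well. The regime $d\asymp n$ is not treated.

Section 2 states the main theorem, and Section 3 states the two results on which it rests. Sections 4 and 5 treat least median of squares and maximum score. The general results are proved in Section 6.

Throughout, $P_n$ is the empirical measure of $n$ independent observations from a distribution $P$, which may change with $n$. Write $\|\cdot\|$ for the Euclidean norm, $B_K$ for the centered ball of radius $K$, and $G$ for a standard normal vector in $\mathbb R^d$. The positive constants $c$ and $C$ do not depend on $n$. Suprema are assumed measurable. The classical inequalities used by name can be found in [2]. The following bound is also needed (Giné and Koltchinskii [11]). Let $\mathcal F$ consist of differences of indicators of sets from a class of VC dimension at most $Cd$, and let $\sup_{\mathcal F}Pf^2\le v\le1$. Then

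$$\mathbb E\sup_{\mathcal F}|(P_n-P)f|\le C\sqrt{\frac{vd\log(e/v)}n}+C\,\frac{d\log(e/v)}n.\tag{1}$$

**2. Limiting distribution.** Let $d=d_n\to\infty$ and $d/n\to0$. Place the population maximizer at the origin and set $g_t=f_t-f_0$. Two numbers $\kappa$ and $\sigma$, bounded away from zero and infinity, measure the curvature and the noise of the criterion. Define

$$\delta=\Big(\frac{\sigma^2d}{\kappa^2n}\Big)^{1/3},\qquad R=\Big(\frac{27}{32}\Big)^{1/6}=0.972\ldots$$

THEOREM 1. *Suppose that the following conditions hold for some fixed $r_0\in(0,1]$:*

(i) *The functions $f_t$, $t\in B_{r_0}$, are indicators of sets from a class of VC dimension at most $Cd$.*

(ii) *For $s,t\in B_{r_0}$, $Pg_t\le-c\|t\|^2$ and $P(f_t-f_s)^2\le C\|t-s\|$.*

(iii) *For each fixed $K$, uniformly over $s,t\in B_{K\delta}$,*

$$Pg_t=-\tfrac12\kappa\,t'Vt+o(\delta^2),\qquad \big|P(f_t-f_s)^2-\sigma^2\|t-s\|\big|\le C\|t-s\|_\infty+o(\delta).$$

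*Here $V$ is a symmetric matrix with eigenvalues in $[c,C]$ and $\operatorname{tr}(V-I)^2=o(d)$.*

(iv) *$\|t_n\|=o_p(1)$ and, for each fixed $K$, $P_ng_{t_n}\ge\sup_{B_{K\delta}}P_ng_t-o_p(\delta^2+\|t_n\|^2)$.*

*Then, for every sequence of $1$-Lipschitz functions $F_n:\mathbb R^d\to\mathbb R$,*

$$F_n(t_n/\delta)-\mathbb EF_n(RG/\sqrt d)\to0\quad\text{in probability}.\tag{2}$$

*Moreover,*

$$P_ng_{t_n}=\big(\tfrac32R^2+o_p(1)\big)\kappa\delta^2,\qquad Pg_{t_n}=-\big(\tfrac12R^2+o_p(1)\big)\kappa\delta^2.\tag{3}$$

REMARK. Conditions (i)–(iv) parallel those of Kim and Pollard. The term $\|t-s\|_\infty$ in (iii) is the Berry–Esseen error that arises for non-Gaussian covariates. The freedom in $V$ accommodates heteroscedasticity. Conclusion (2) says that no prespecified Lipschitz function distinguishes $t_n/\delta$ from a Gaussian vector.

COROLLARY 1. *Under the conditions of Theorem 1:*

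(a) *$\|t_n\|/\delta\to R$ in probability.*

(b) *The empirical distribution of the $d$ numbers $\sqrt d\,t_{n,j}/\delta$ converges in probability to $N(0,R^2)$ in the quadratic Wasserstein distance.*

(c) *If $t_{n,2},\dots,t_{n,d}$ are exchangeable, then any fixed number of them, multiplied by $\sqrt d/\delta$, converge jointly to independent $N(0,R^2)$ variables.*

(d) *Let $t_n'$ and $t_n''$ be computed from the two halves of the sample, each satisfying (iv). Set $s_n=2^{-5/6}\|t_n'-t_n''\|/\sqrt d$. Then $s_n\sqrt d/(R\delta)\to1$ in probability.*

The difference $t_n'-t_n''$ does not involve the unknown parameter. By (b) and (d), the usual normal confidence intervals with standard error $s_n$ cover the nominal proportion of the coordinates. Under (c), each of those intervals is asymptotically valid on its own.

**3. Gaussian approximation.** The localized empirical process is

$$W_n(u)=\frac{(P_n-P)g_{\delta u}}{\kappa\delta^2}.$$

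Let $X$ be Lévy's Brownian field on $\mathbb R^d$, normalized by

$$X(0)=0,\qquad \mathbb EX(u)=0,\qquad \mathbb E[X(u)-X(v)]^2=\|u-v\|/d.$$

This Gaussian field has continuous paths and stationary increments. Its law is rotation invariant, and $X(r\,\cdot)$ has the law of $\sqrt r\,X$. The next theorem takes the place of the uniform limit theorem of the fixed-dimensional theory.

THEOREM 2. *Assume (i)–(iii) and fix $K$. Let $T_n\subset B_K$ be nonempty deterministic sets, and let $\Pi_n$ be deterministic functions on $B_K$ with uniformly bounded Lipschitz constants. Then*

$$\sup_{T_n}(W_n-\Pi_n)-\mathbb E\sup_{T_n}(X-\Pi_n)\to0\quad\text{in probability}.$$

Write $w(T)=\mathbb E\sup_TX$, and let $S$ be the unit sphere of $\mathbb R^d$.

THEOREM 3. (a) *As $d\to\infty$, $w(S)\to\Lambda:=(27/2)^{1/4}$.*

(b) *For all positive $\eta$ and $a$ there is a positive $\gamma$ with the following property. If the closed $\eta$-neighborhood of $A_d\subset S$ in $S$ has uniform probability at most $e^{-ad}$, then $\limsup_dw(A_d)\le\Lambda-\gamma$.*

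These results explain the constants in Theorem 1. On the sphere of radius $r$, the maximum of $X(u)-\|u\|^2/2$ is close to $\Lambda\sqrt r-r^2/2$. This function of $r$ has the unique maximizer $(\Lambda/2)^{2/3}=R$, and its maximum is $3R^2/2$.

**4. Example: least median of squares.** Suppose that $Y=x'\beta+e$, where $x=(1,x_2,\dots,x_d)'$. The covariates $x_j$ are independent, with mean zero, variance one and uniformly bounded fourth moments. Affine transformations of such designs are covered by equivariance.

The error $e$ is independent of $x$ and has a fixed bounded density $h$. Assume that the shortest interval of probability one half is unique. After a shift of the intercept, it is $[-\rho,\rho]$. Assume that $h$ is positive and differentiable at $\pm\rho$. Optimality of the interval forces $h(\rho)=h(-\rho)$. Set

$$\kappa=h'(-\rho)-h'(\rho),\qquad \sigma^2=2h(\rho)\sqrt{2/\pi},$$

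and assume that $\kappa>0$. Let $\{|y-x'\beta_n|\le r_n\}$ be a slab with the smallest half-width $r_n$ among those containing at least half of the observations. For $d=1$ this is the shorth problem in Section 6 of [21].

THEOREM 4. *If $d\to\infty$ and $d/n\to0$, then Theorem 1 applies to $t_n=\beta_n-\beta$ with $V=I$. Furthermore,*

$$r_n-\rho=-\frac1{2h(\rho)}\Big[\frac{\zeta_n}{\sqrt n}+\big(\tfrac32R^2+o_p(1)\big)\Big(\frac{\sigma^4}\kappa\Big)^{1/3}\Big(\frac dn\Big)^{2/3}\Big],\tag{4}$$

*where $\zeta_n=\sqrt n\,(P_n1\{|e|\le\rho\}-\tfrac12)\rightsquigarrow N(0,\tfrac14)$. If the covariates are identically distributed and the estimator is equivariant under their permutations, then for each fixed $j\ge2$,*

$$n^{1/3}d^{1/6}(\beta_{n,j}-\beta_j)\rightsquigarrow N\big(0,\;3\cdot2^{-5/3}(\sigma/\kappa)^{4/3}\big).$$

Thus the root-$n$ limit of the half-width is the same as in fixed dimension exactly when $d=o(n^{1/4})$. At $d\asymp n^{1/4}$ the limit acquires a shift. Beyond that point, the two components of the criterion trade places and the cube-root component dominates.

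PROOF. Take $f_t=1\{|e-x't|\le\rho\}$. Slabs have VC dimension $O(d)$, which gives (i).

The function $\psi(m)=P\{|e-m|\le\rho\}$ satisfies $\psi(m)=\frac12-\frac12\kappa m^2+o(m^2)$ near zero. By uniqueness of the shortest interval, $\psi(m)\le\frac12-c\min(m^2,1)$ everywhere. Note that $Pf_t=\mathbb E\psi(x't)$, that $\mathbb E(x't)^2=\|t\|^2$, and that $\mathbb E(x't)^4\le C\|t\|^4$. Uniform integrability and the Paley–Zygmund inequality give

$$Pg_t=-\tfrac12\kappa\|t\|^2+o(\|t\|^2),\qquad Pg_t\le-c\min(\|t\|^2,1),\tag{5}$$

uniformly in $n$.

Since $h$ is bounded and differentiable at $\pm\rho$, the inequality $|h(y\pm\rho)-h(\rho)|\le C|y|$ holds for all $y$. Hence $P(f_t-f_s)^2\le C\|t-s\|$ for all $s$ and $t$, and on $B_{K\delta}$,

$$P(f_t-f_s)^2=2h(\rho)\,\mathbb E|x'(t-s)|+O(\delta^2).$$

The Berry–Esseen bound in the Wasserstein distance [6] gives $\mathbb E|x'u|=\sqrt{2/\pi}\,\|u\|+O(\|u\|_\infty)$. Here the intercept changes either side by at most $|u_1|$. Conditions (ii) and (iii) follow.

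Turn to (iv). Define $L_n(t,r)=P_n1\{|e-x't|\le r\}$, and let $L$ be its population version. By (1), $\sup|L_n-L|=O_p(\delta^{3/2})$. For all small $v\ge0$,

$$\sup_tL(t,\rho-v)\le\tfrac12-cv,\qquad L(0,\rho+v)\ge\tfrac12+cv.$$

To see the first inequality, condition on $m=x't$. Use the positivity of $h$ near $\pm\rho$ when $m$ is small, and the bound on $\psi$ otherwise. It follows that $r_n-\rho=O_p(\delta^{3/2})$. Consequently $L(t_n,\rho)\ge\frac12-o_p(1)$, and (5) gives $\|t_n\|=o_p(1)$.

For $|v|\le\delta^{5/4}$, the indicators of concentric slabs with half-widths $\rho+v$ and $\rho$ differ on a set of probability $O(\delta^{5/4})$. By (1), the supremum of $|P_n-P|$ over these differences is $o_p(\delta^2)$. Also,

$$L(t,\rho+v)-L(t,\rho)=2h(\rho)v+O(|v|\,\|t\|+v^2).$$

Therefore, uniformly over all $t$ and $|v|\le\delta^{5/4}$,

$$L_n(t,\rho+v)=L_n(0,\rho)+2h(\rho)v+P_ng_t+o_p(\delta^2+\|t\|^2).\tag{6}$$

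The definition of the estimator implies

$$L_n(t,r_n-\delta^3)<\tfrac12\le L_n(t_n,r_n)\quad\text{for every }t.$$

Substitute (6) into both sides. Letting $t$ range over $B_{K\delta}$ gives (iv), so Theorem 1 applies. Taking $t=t_n$ then gives

$$\tfrac12=L_n(0,\rho)+2h(\rho)(r_n-\rho)+P_ng_{t_n}+o_p(\delta^2).$$

Together with (3), this is (4). The last assertion is Corollary 1(c). □

**5. Example: maximum score.** Let $x$ be standard normal in $\mathbb R^{d+1}$, let $Y\in\{-1,1\}$, and let $\theta_0$ be a unit vector. Write $x=(z,y)$, where $z=x'\theta_0$ and $y\in\mathbb R^d$ is the orthogonal component. Suppose that $m(z,y)=\mathbb E(Y\mid x)$ satisfies

$$m(z,y)\operatorname{sign}(z)\ge c\min(|z|,1),\qquad |m(z,y)-z\,a(y)|\le|z|\,\epsilon(|z|).$$

Here $c\le a(y)\le C$, and $\epsilon$ is a fixed bounded function that tends to zero at the origin. In the model $Y=\operatorname{sign}(x'\theta_0+e)$ with conditional median zero, $a$ is twice the conditional density of $e$ at zero, evaluated on the boundary $z=0$. It may depend on $y$ in an arbitrary way.

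Let $\theta_n$ maximize $P_n1\{Y=\operatorname{sign}(x'\theta)\}$ over unit vectors $\theta$.

THEOREM 5. *If $d\to\infty$ and $d/n\to0$, then Theorem 1 applies to $t_n=\theta_n/(\theta_n'\theta_0)-\theta_0$, with $\sigma^2=1/\pi$ and $\kappa=\mathbb Ea(y)/\sqrt{2\pi}$. In particular,*

$$\|\theta_n-\theta_0\|=(R+o_p(1))\Big(\frac d{\pi\kappa^2n}\Big)^{1/3},$$

*and the excess misclassification probability of $\theta_n$ equals*

$$\big(3\cdot2^{-8/3}+o_p(1)\big)(\pi^2\kappa)^{-1/3}(d/n)^{2/3}.$$

PROOF. The excess misclassification probability of $\theta$ is the integral of $|m|$ over the set where $x'\theta$ and $z$ have different signs. If $\theta$ makes the angle $\vartheta$ with $\theta_0$, this set has probability $\vartheta/\pi$. Since $P\{|z|\le\vartheta/4\}\le\vartheta/5$, the excess is at least $c\vartheta^2$. The classifiers form a class of VC dimension $O(d)$, so (1) implies consistency.

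Set $f_t=1\{Y=\operatorname{sign}(z+y't)\}$. Conditions (i) and (iv) and the first half of (ii) now hold. Let $\Phi$ be the standard normal distribution function. Then

$$P(f_t-f_s)^2=\mathbb E|\Phi(y't)-\Phi(y's)|.$$

This is at most $\|t-s\|/\pi$, and on $B_{K\delta}$ it equals $\|t-s\|/\pi+O(\delta^3)$. Integrating $|m|$ over $z$ between $0$ and $-y't$ gives

$$Pg_t=-\tfrac12\kappa\,t'Vt+o(\|t\|^2),\qquad V=\mathbb E[a(y)yy']/\mathbb Ea(y).$$

The eigenvalues of $V$ are bounded away from zero and infinity. Bessel's inequality for the Hermite polynomials of degree two gives

$$\operatorname{tr}(V-I)^2\le2\operatorname{Var}a(y)/(\mathbb Ea(y))^2=O(1).$$

This completes (ii) and (iii). Finally, $\theta_n-\theta_0=t_n+O(\|t_n\|^2)$. □

Corollary 1(b) holds here in any prespecified orthonormal basis of $\theta_0^\perp$. Suppose in addition that $m$ depends only on $z$ and that ties are broken equivariantly. Then the law of $t_n$ is rotation invariant, and every prespecified unit contrast orthogonal to $\theta_0$ is asymptotically normal.

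**6. Proofs.** One consequence of Gaussian concentration is used repeatedly. Let $M_1,\dots,M_N$ be suprema of Gaussian processes, possibly dependent and not centered, whose pointwise variances are at most $C/d$. Then

$$\operatorname{Var}M_j\le C/d,\qquad 0\le\mathbb E\max_jM_j-\max_j\mathbb EM_j\le C\sqrt{(\log N)/d}.\tag{7}$$

6.1. *A modulus of continuity.* A direct application of (1) would lose a logarithm. The next lemma uses it only at the end of a chain of Euclidean nets.

LEMMA 1. *Assume (i) and (ii). For $0<r\le r_0$ and $d/n\le\eta\le1$,*

$$\mathbb E\sup_{\substack{s,t\in B_r\\ \|t-s\|\le\eta r}}|(P_n-P)(f_t-f_s)|\le C\sqrt{\frac{r\eta\log(e/\eta)\,d}n}+C\,\frac dn\log^2\frac nd.$$

PROOF. Let $\pi_j$ map $B_r$ into a subset of at most $(3\cdot2^j)^d$ points, with $\|\pi_jt-t\|\le2^{-j}r$. Put $j_0=\lfloor\log_2(1/\eta)\rfloor$ and $J=\lceil\log_2(n/d)\rceil$. Join $t$ to $s$ through

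$$\pi_Jt,\ \dots,\ \pi_{j_0}t,\ \pi_{j_0}s,\ \dots,\ \pi_Js.$$

A link between net points, the finer of which has level $j$, yields one of at most $e^{C(j+1)d}$ functions. Each has second moment at most $Cr2^{-j}$. By Bernstein's inequality, the expected maximum of $|P_n-P|$ over these functions is at most

$$C\sqrt{r2^{-j}(j+1)d/n}+C(j+1)d/n.$$

Sum over $j_0\le j\le J$. The two end links have second moments at most $Cd/n$, so by (1) they contribute at most $C(d/n)\log(n/d)$. □

Since $d/n\asymp\delta^3$, the last term in the lemma is $o(\delta^2)$. Thus, for fixed $K$ and $\eta\le K$,

$$\limsup_n\ \mathbb E\sup_{\substack{u,v\in B_K\\ \|u-v\|\le\eta}}|W_n(u)-W_n(v)|\le C\sqrt{\eta\log(eK/\eta)}.\tag{8}$$

Dudley's entropy bound gives the same inequality for $X$ in every dimension.

6.2. *Proof of Theorem 2.* By (8) and the Lipschitz condition, $T_n$ may be replaced with an $\eta$-net for a fixed $\eta$, which is sent to zero at the end. Assume therefore that $T=T_n$ has at most $e^{Ld}$ points, with $L$ fixed. Constants in this proof may depend on $K$. Let $\Gamma_n$ be the centered Gaussian process with the covariance of $W_n$.

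*Step 1: passing from $W_n$ to $\Gamma_n$.* Write $W_n=\sum_i\xi_i$ and $\Gamma_n=\sum_i\gamma_i$ as sums of $n$ independent centered vectors indexed by $T$. The $\gamma_i$ are Gaussian, independent of the data, and have the covariance of $\xi_i$. Condition (ii) and the definition of $\delta$ give

$$|\xi_i(u)|\le C\delta/d,\qquad \mathbb E\xi_i(u)^2=\mathbb E\gamma_i(u)^2\le C/(nd).\tag{9}$$

Fix $\beta>0$, set $\lambda=\beta d$, and define

$$\Psi(z)=\lambda^{-1}\log\sum_{u\in T}\exp\{\lambda[z(u)-\Pi_n(u)]\}.$$

This differs from $\max_T(z-\Pi_n)$ by at most $L/\beta$.

For vectors $z$ and $y$, let $\langle\cdot\rangle_s$ denote averaging over $u$ with weights proportional to $\exp\{\lambda[z(u)+sy(u)-\Pi_n(u)]\}$. The first derivative of $s\mapsto\Psi(z+sy)$ is $\langle y\rangle_s$. The third is $\lambda^2\langle(y-\langle y\rangle_s)^3\rangle_s$. By Jensen's inequality, its absolute value is at most

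$$8\lambda^2\langle|y|^3\rangle_s\le8\lambda^2\big\langle|y|^3e^{\lambda s(y-\langle y\rangle_0)}\big\rangle_0.\tag{10}$$

Replace the $\xi_i$ with the $\gamma_i$ one at a time, and expand around the sum $z$ of the other $n-1$ vectors. The terms of order at most two have equal expectations. The weights in $\langle\cdot\rangle_0$ are independent of the vector being replaced.

For $y=\xi_i$, the exponent in (10) is $O(\beta\delta)$. By (9), the expectation of (10) is then $O(\beta^2\delta/n)$ for $0\le s\le1$. For $y=\gamma_i$, the exponent is conditionally centered Gaussian with variance $O(\beta^2d/n)$. By the Cauchy–Schwarz inequality, the expectation of (10) is then $O(\lambda^2(nd)^{-3/2})$. Summing over $i$ gives

$$|\mathbb E\Psi(W_n)-\mathbb E\Psi(\Gamma_n)|\le C\beta^2\big(\delta+\sqrt{d/n}\big)\to0.$$

The Efron–Stein inequality, the formula for the first derivative and (9) give

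$$\operatorname{Var}\Psi(W_n)\le\sum_i\mathbb E[\Psi(W_n)-\Psi(W_n-\xi_i)]^2\le\sum_i\int_0^1\mathbb E\langle\xi_i^2\rangle_s\,ds=O(1/d).$$

Let $n\to\infty$ and then $\beta\to\infty$ to conclude that

$$\max_T(W_n-\Pi_n)=\mathbb E\max_T(\Gamma_n-\Pi_n)+o_p(1).$$

*Step 2: passing from $\Gamma_n$ to $X$.* Conditions (ii) and (iii) imply, uniformly on $B_K$,

$$d\,\mathbb E[\Gamma_n(u)-\Gamma_n(v)]^2=\|u-v\|+O(\|u-v\|_\infty)+o(1).$$

Round each coordinate of $u\in T$ toward zero to a multiple of $d^{-1/4}$, and group together the points with the same rounding. A rounded vector has at most $K^2\sqrt d$ nonzero coordinates, so the number of groups is $\exp\{O(\sqrt d\log d)\}$. Within a group, $\|u-v\|_\infty\le2d^{-1/4}$. There the variances of the increments of $\Gamma_n$ and $X$ differ by $o(1/d)$.

Chatterjee [4] proved the following comparison. If two Gaussian vectors of length $N$ have equal means, and the variances of their increments differ by at most $\Delta$, then their expected maxima differ by at most $\sqrt{\Delta\log N}$. Hence the expected maxima of $\Gamma_n-\Pi_n$ and $X-\Pi_n$ over a group differ by $o(1)$, uniformly over the groups. Apply (7) to the maximum over the groups, for each of the two processes. □

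6.3. *Proof of Theorem 3.* The proof of (a) uses the following form of Theorem 1 of Chen and Sen [7]. Let $\zeta$ be a nonzero polynomial with nonnegative coefficients and $\zeta(0)=\zeta'(0)=0$. Let $H$ be a centered Gaussian field on $S$ with covariance $\zeta(u'v)/d$, and let $b\ge0$. Then

$$\lim_d\mathbb E\max_{u\in S}[H(u)+\sqrt b\,u_1]=\inf_\chi\frac12\Big[b\chi(0)+\int_0^1\Big(\zeta''\chi+\frac1\chi\Big)dq\Big].\tag{11}$$

The infimum is over continuous, positive, nonincreasing, concave functions $\chi$ on $[0,1]$. In the notation of [7], $\chi(q)=L-\int_0^q\alpha$.

On $S$, the covariance of $X$ is $\xi(u'v)/d$, where

$$\xi(q)=1-\sqrt{(1-q)/2}=\sum_{j\ge0}a_jq^j,\qquad a_j>0.$$

Represent $X$ on $S$ as a sum of independent fields with covariances $a_j(u'v)^j/d$. The term $j=0$ is a centered constant and does not affect $w(S)$. The term $j=1$ is $\sqrt{a_1/d}\,G'u$. By rotation invariance it can be replaced with $\sqrt{a_1}\,u_1$, at a cost of $o(1)$.

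The sum of the terms with $j>J$ has increments of variance at most

$$d^{-1}\min\Big(\|u-v\|,\ 4\sum_{j>J}a_j\Big).$$

By Dudley's bound, its expected maximum tends to zero as $J\to\infty$, uniformly in $d$. It remains to find the limit of the right side of (11), with $b=a_1=\xi'(0)$ and $\zeta=\zeta_J=\sum_{j=2}^Ja_jq^j$. Call that quantity $\Lambda_J$.

Note that $\xi'(q)=2^{-3/2}(1-q)^{-1/2}$ and $\xi''(q)=2^{-5/2}(1-q)^{-3/2}$. The point $q_0=2/3$ solves $\xi'(q_0)=q_0\xi''(q_0)$. Define

$$k(q)=\xi''(q\vee q_0),\qquad \nu=k-\xi''.$$

Then $\nu\ge0$, and $\int_0^1\nu=q_0\xi''(q_0)-\xi'(q_0)+\xi'(0)=a_1$.

Every admissible $\chi$ is nonincreasing, so $a_1\chi(0)\ge\int\nu\chi$. The arithmetic–geometric mean inequality and monotone convergence give

$$\Lambda_J\ge\int_0^1\sqrt{\nu+\zeta_J''}\,dq\ \longrightarrow\ \int_0^1\sqrt k\,dq.$$

For the reverse inequality, take $\chi_*=k^{-1/2}=2^{5/4}(1-q\vee q_0)^{3/4}$. This function is concave and nonincreasing. It is constant on the support of $\nu$, so $a_1\chi_*(0)=\int\nu\chi_*$. Use $\chi_*+\varepsilon$ in (11), let $\varepsilon\to0$, and recall that $\zeta_J''\le\xi''$. The result is $\Lambda_J\le\int\sqrt k$. Finally,

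$$\int_0^1\sqrt k\,dq=2^{-5/4}\big(\tfrac23\,3^{3/4}+4\cdot3^{-1/4}\big)=(27/2)^{1/4}.$$

This proves (a).

For (b), consider the set of near-maximizers

$$S_\gamma=\{u\in S:X(u)\ge\max_SX-\gamma\}.$$

Let $N$ be the largest size of an $\eta$-separated subset of $S_\gamma$, and let $X'$ be an independent copy of $X$. The field $X+sX'$ has the law of $\sqrt{1+s^2}\,X$. Condition on $X$ and apply Sudakov's inequality to $X'$ on the separated subset:

$$\sqrt{1+s^2}\,w(S)\ge w(S)-\gamma+cs\sqrt\eta\ \mathbb E\sqrt{(\log N)/d}.$$

By (a), $w(S)$ is bounded. The choice $s=\sqrt\gamma$ therefore gives

$$\mathbb E\sqrt{(\log N)/d}\le C\sqrt{\gamma/\eta}.$$

The set $S_\gamma$ is covered by $N$ balls of radius $\eta$ with centers in $S$. Its law does not change under an independent uniform rotation. After such a rotation, each center falls within distance $\eta$ of $A_d$ with probability at most $e^{-ad}$. Hence

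$$\mathbb P\{S_\gamma\cap A_d\ne\emptyset\}\le\mathbb P\{N>e^{ad/2}\}+e^{-ad/2}\le C\sqrt{\gamma/(a\eta)}+o(1).$$

Choose $\gamma$ so that the right side is eventually below $1/2$. With probability at least $1/2$, it then holds that $\sup_{A_d}X\le\max_SX-\gamma$. Both suprema have variance $O(1/d)$ by (7). Thus $w(A_d)\le w(S)-\gamma+o(1)$. □

6.4. *Proof of Theorem 1.* Start with the rate. Conditions (ii) and (iv) imply that, with probability tending to one,

$$(P_n-P)g_{t_n}\ge c\|t_n\|^2-\delta^2.$$

By Lemma 1 with $\eta=1$, the expected supremum of $|(P_n-P)g_t|$ over $\|t\|\le\min(2^{j+1}\delta,r_0)$ is at most $C2^{j/2}\delta^2$ for $j\ge0$. Apply Markov's inequality on each shell $2^j\delta<\|t\|\le2^{j+1}\delta$. For large $j_0$ this gives

$$\mathbb P\{\|t_n\|>2^{j_0}\delta\}\le C\sum_{j\ge j_0}2^{-3j/2}+o(1).$$

Thus $u_n=t_n/\delta$ is stochastically bounded, and it is enough to work on $B_K$ for a fixed $K\ge1$. On this ball, uniformly,

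$$\frac{P_ng_{\delta u}}{\kappa\delta^2}=W_n(u)-\tfrac12u'Vu+o(1).\tag{12}$$

For $T\subset B_K$, define $D(T)=\mathbb E\sup_T[X(u)-u'Vu/2]$. By Theorem 2, the supremum of (12) over a deterministic $T$ equals $D(T)+o_p(1)$.

*Removing the exceptional directions.* Choose $\varepsilon_n\to0$ with $\operatorname{tr}(V-I)^2=o(\varepsilon_n^2d)$. Let $U$ be the span of the eigenvectors of $V$ whose eigenvalues differ from one by more than $\varepsilon_n$. Then $\dim U=o(d)$. Write $u=a+b$ with $a\in U$ and $b\perp U$. On $B_K$,

$$u'Vu=a'Va+\|b\|^2+o(1),\qquad a'Va\ge c\|a\|^2.$$

Let $S^\circ$ be the unit sphere of $U^\perp$. Theorem 3 applies to $S^\circ$, because $\dim U^\perp/d\to1$. In particular,

$$D(B_K)\ge D(RS^\circ)\to\Lambda\sqrt R-R^2/2=\tfrac32R^2.\tag{13}$$

Let $T^\circ$ denote the projection of $T\subset B_K$ onto $U^\perp$. For each fixed $a$, stationarity of the increments gives $\mathbb E\sup_{b\in T^\circ}X(a+b)=w(T^\circ)$. For each fixed $\eta$, the ball $U\cap B_K$ has an $\eta$-net of size $e^{o(d)}$. Combine (7) with the modulus bound (8) for $X$, and let $\eta\to0$. The conclusion is that

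$$w(T)\le w(T^\circ)+o(1),\quad\text{uniformly in }T.$$

*An upper bound on $D$.* Split $T$ into cells on which $(\|a\|,\|b\|)$ lies in a square $[\alpha,\alpha+\eta)\times[r,r+\eta)$. The number of cells does not depend on $n$. Let $A_{\alpha,r}\subset S^\circ$ be the set of directions $b/\|b\|$ that occur in a cell, with an arbitrary direction assigned to $b=0$. The preceding bound, scaling, (7) and (8) give

$$D(T)\le\max_{\alpha,r}\Big[\sqrt r\,w(A_{\alpha,r})-\tfrac12r^2-c\alpha^2\Big]+C\sqrt{\eta\log(eK/\eta)}+o(1),\tag{14}$$

where the maximum is over the nonempty cells. Take $T=B_K$, use $w(A_{\alpha,r})\le\Lambda+o(1)$, and let $\eta\to0$. Together with (13), this shows that $D(B_K)\to3R^2/2$. Condition (iv) now gives the first assertion in (3).

*Locating the maximizer.* Let $\omega$ be uniform on $S^\circ$, and put $\mu_n=\mathbb EF_n(R\omega)$. For a fixed $\varepsilon\in(0,1)$, define

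$$T_n=\{u\in B_K:|F_n(u)-\mu_n|>\varepsilon\}.$$

Apply (14) to $T_n$ with $\eta\le\varepsilon/8$. There are two kinds of cells.

First suppose that $\alpha+|r-R|\ge\varepsilon/4$. Since $R$ is the unique maximizer of $\Lambda\sqrt r-r^2/2$, the bracket in (14) is at most $3R^2/2-c_1+o(1)$. The constant $c_1>0$ does not depend on $\eta$.

In any other cell, $r\ge R/2$, and every point satisfies $\|u-Rb/\|b\|\|\le\varepsilon/2$. Hence

$$A_{\alpha,r}\subset A=\{v\in S^\circ:|F_n(Rv)-\mu_n|>\varepsilon/2\}.$$

By concentration of measure on the sphere, the $\varepsilon/4$-neighborhood of $A$ has probability at most $2e^{-c\varepsilon^2d}$. Theorem 3(b) shows that the bracket is at most $3R^2/2-\gamma\sqrt{R/2}+o(1)$. Again, $\gamma>0$ does not depend on $\eta$.

Taking $\eta$ small yields $\limsup_nD(T_n)<3R^2/2$. On the other hand, the criterion (12) equals $3R^2/2+o_p(1)$ at $u_n$. Theorem 2 therefore implies $\mathbb P\{u_n\in T_n\}\to0$. Since $K$ and $\varepsilon$ are arbitrary, $F_n(u_n)-\mu_n\to0$ in probability.

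Realize $\omega$ as the normalized projection of $G$ onto $U^\perp$. Then $\mathbb E\|\omega-G/\sqrt d\|\to0$, which proves (2). Apply (2) to a constant multiple of $u\mapsto\|V^{1/2}u\|$, and note that $\operatorname{tr}V/d\to1$. It follows that $u_n'Vu_n\to R^2$ in probability, and (iii) gives the second assertion in (3). □

6.5. *Proof of Corollary 1.* For (a), take $F_n(u)=\|u\|$.

For (b), let $F_n(u)$ be the quadratic Wasserstein distance between the empirical distribution of the numbers $\sqrt d\,u_j$ and $N(0,R^2)$. This function is $1$-Lipschitz, and $\mathbb EF_n(RG/\sqrt d)\to0$.

Under exchangeability, finitely many fixed coordinates have the law of a sample drawn without replacement from the $d-1$ coordinates. Thus (c) follows from (b).

For (d), the half-samples have the scale $\delta'=(2^{1/3}+o(1))\delta$. Because (2) holds for every sequence $F_n$, it holds uniformly over deterministic $1$-Lipschitz functions. Condition on $t_n''$ and apply it to $F_n(u)=\|u-t_n''/\delta'\|$. Uniformly in $v$,

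$$\mathbb E\|RG/\sqrt d-v\|=(R^2+\|v\|^2)^{1/2}+o(1).$$

By (a), $\|t_n''\|/\delta'\to R$. Hence $\|t_n'-t_n''\|/\delta\to2^{5/6}R$ in probability. □
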